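\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsfonts}
\usepackage[all]{xy}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\Sn}{\mathfrak{S}}
\newcommand{\An}{\mathfrak{A}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[Varieties without holomorphic forms]{Twisted pencils and the fundamental groups of varieties without holomorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section*{Introduction}

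One of the main problems about surfaces with $p_g=q=0$ is to find out which fundamental groups they can have (see \cite{dol}, \cite{bcp}, \cite{bcgp}). This paper is concerned with the same problem in higher dimension. We work over $\CC$ and use the terminology of \cite{os}.

\begin{definition}
A smooth connected projective variety $X$ is {\em $\sO$-acyclic} if $H^p(X,\sO_X)=0$ for all $p>0$, that is, if it carries no nonzero holomorphic form of positive degree.
\end{definition}

Every variety with $\CH_0(X)=\ZZ$ is $\sO$-acyclic (\cite{bs}).

In dimension two very few finite groups occur. The minimal surfaces of general type with $p_g=0$ form a bounded family, so they contribute finitely many groups. For the other $\sO$-acyclic surfaces a finite fundamental group is cyclic, dihedral, $\An_4$, $\Sn_4$ or $\An_5$ (\cite{dol}). In particular all these groups have a cyclic subgroup of bounded index. The question is whether the absence of holomorphic forms imposes a restriction of this kind in every dimension.

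The usual constructions do not decide it. The Godeaux--Serre varieties (\cite{serre}) realize all finite groups, but in general they have many canonical forms. Schreieder's method for prescribing Hodge numbers (\cite{schreieder}) removes forms by dividing by automorphisms with fixed points, and by Armstrong's theorem (\cite{armstrong}) these automorphisms become trivial in the fundamental group of the quotient. Products of surfaces give no new composition factors.

Our first result shows that the restriction disappears in dimension four, even for varieties with trivial Chow group of zero-cycles.

\begin{theo}\label{A}
For every $n\geq 2$ there is a smooth projective fourfold $X$ with $\CH_0(X)=\ZZ$ and $\pi_1(X)\cong \Sn_n$. In particular, every finite group is a subgroup of the finite fundamental group of an $\sO$-acyclic fourfold.
\end{theo}

If the dimension is allowed to grow we obtain many more groups. For a finite group $G$ acting faithfully on a smooth projective variety $Z$, let $\pi_1^{orb}(Z,G)$ be the group of all lifts of elements of $G$ to the universal cover of $Z$. It is an extension of $G$ by $\pi_1(Z)$.

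\begin{theo}\label{B}
If $Z/G$ is rational, then there is an $\sO$-acyclic variety $X$ with $\pi_1(X)\cong\pi_1^{orb}(Z,G)$. The corresponding \'etale $G$-cover of $X$ has a dominant rational map to $Z$.
\end{theo}

Both theorems are proved by comparing two fibrations over a birational model $B$ of $Z/G$:
\begin{equation}\label{diagram}
\xymatrix{
X \ar@{-->}[dr] && Y \ar@{-->}[dl]\\
& X/C \sim Y/C \ar@{-->}[d] \\
& B .
}
\end{equation}
Here $Y$ is a fibre product of pencils of varieties with trivial canonical class, and $C$ is a finite abelian group acting on the fibres. The variety $X$ is the twist of $Y$ by a ramified $C$-cover of $B$. The group $C$ acts trivially on the holomorphic forms of the fibres, so twisting creates no new forms. It does create multiple fibres, and these produce the fundamental group. For Theorem \ref{A} two elliptic pencils are enough. For Theorem \ref{B} we need arbitrarily many pencils, and we construct them with so little variation that their fibre product still has no forms.

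From Theorem \ref{B} and its relative version, Theorem \ref{relative}, we deduce the following.

\begin{cor}\label{C}
\hfill
\begin{itemize}
\item[i)] A finite group is the fundamental group of an $\sO$-acyclic variety if it acts faithfully on a simply connected smooth projective variety with stably rational quotient. This applies to all groups for which Noether's problem over $\CC$ has a positive answer, for instance the complex reflection groups, and to all finite subgroups of $PGL_3(\CC)$.
\item[ii)] If $\Gamma$ is the fundamental group of an $\sO$-acyclic variety, so is $N\rtimes\Gamma$, for every finite $\Gamma$-module $N$.
\item[iii)] Every projective variety is rationally dominated by a finite \'etale cover of an $\sO$-acyclic variety.
\end{itemize}
\end{cor}

Theorem \ref{A} settles which finite groups occur as subgroups. We do not prove that every finite group occurs as the whole fundamental group, and we do not know whether Theorem \ref{A} holds for threefolds.

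Several classical ideas enter the proofs. The twist is an algebraic form of the logarithmic transformations behind Dolgachev surfaces (\cite{dol}). The use of two rational elliptic surfaces whose singular fibres are in general position goes back to Schoen (\cite{schoen}). Complete intersections which avoid prescribed fixed loci are those of Godeaux and Serre, and our auxiliary branch divisors are chosen as in Kawamata's covering trick (\cite{kawamata}).

\section{Twisted pencils and their arcs}

Let $V$ be a smooth quasi-projective variety. An {\em arc} in $V$ is a holomorphic map $\alpha$ from a small punctured disc to $V$ which extends across the origin to one, hence to every, projective compactification. Its value at the origin is its {\em centre}. Its {\em loop} is the image of a small circle around the origin, considered up to conjugacy in $\pi_1(V)$.

We shall constantly use the following standard fact.

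\begin{rem}\label{arcs}
Let $\bar V$ be a smooth projective compactification of $V$. Then $\pi_1(V)\to\pi_1(\bar V)$ is onto. Its kernel contains the loop of every arc. It is normally generated by the meridians of the divisorial components of $\bar V\setminus V$, and these are loops of arcs.

Suppose that $\bar V\setminus V=\bigcup \Delta_j$ has simple normal crossings, with meridians $\gamma_j$. Then the loop of $\alpha$ is a product of commuting conjugates of the elements $\gamma_j^{\alpha\cdot\Delta_j}$, where $\alpha\cdot\Delta_j$ is the order of contact.
\end{rem}

\begin{definition}
A {\em cyclic pencil} consists of a smooth projective variety $M$, an automorphism $g$ of finite order $e$, and a linear pencil $(F_\lambda)_{\lambda\in\PP^1}$ of $g$-invariant divisors whose general member is smooth and connected.
\end{definition}

Let $B$ be a smooth projective variety, $\lambda$ a nonconstant rational function on $B$, and $u$ a nonzero rational function on $B$. Let $U\subset B$ be a dense open set on which $u$ is invertible, $\lambda$ is regular, and all the $F_{\lambda(b)}$ are smooth. Put $\xi=\exp(2\pi i/e)$. The {\em twist} of the pencil by $(\lambda,u)$ is the quotient of
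$$
\{(b,w,x)\in U\times\CC^*\times M \mid w^e=u(b),\ x\in F_{\lambda(b)}\}
$$
by the free action $(b,w,x)\mapsto(b,\xi w,gx)$. It is smooth and projective over $U$, with fibres $F_{\lambda(b)}$.

\begin{lemma}\label{lift}
Let $\alpha$ be an arc in $U$ and $v=\ord(u\circ\alpha)$.
\begin{itemize}
\item[a)] If the family $(F_\lambda)$ has a rational section over $\PP^1$ consisting of fixed points of $g^v$, then $\alpha$ lifts to an arc in the twist.
\item[b)] If $\alpha$ lifts and $\lambda\circ\alpha$ tends to $\lambda_0\in\PP^1$, then $g^v$ has a fixed point on $F_{\lambda_0}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $t=\sigma^e$, where $t$ is the parameter of $\alpha$, and choose $w(\sigma)$ with $w(\sigma)^e=u(\alpha(\sigma^e))$. Then $w(\xi\sigma)=\xi^vw(\sigma)$. The lifts of $\alpha$ therefore correspond to the arcs $x(\sigma)$ in $M$ such that
\begin{equation}\label{equiv}
x(\sigma)\in F_{\lambda(\alpha(\sigma^e))},\qquad x(\xi\sigma)=g^vx(\sigma).
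\end{equation}
In a) the section provides such an arc. In b) the point $x(0)$ is the required fixed point.
\end{proof}

The next lemma will be used to kill the meridians of the auxiliary components of $\divi(u)$.

\begin{lemma}\label{kill}
Let $v\in\ZZ$, and let $y\in F_{\lambda_0}$ be a fixed point of $g^v$ which is not a base point of the pencil. Let $z$ be a local coordinate on $\PP^1$ centred at $\lambda_0$. Suppose that near a point $b\in B$ we have $\divi(u)=vH$, where $H=\{h=0\}$, and that $h$ and $z\circ\lambda$ are part of a system of coordinates centred at $b$.

Then there are arcs in $U$ which lift to the twist, meet $H$ transversally, and have centre arbitrarily near $b$.
\end{lemma}

\begin{proof}
Choose coordinates at $y$ in which $g^v$ is diagonal, with eigenvalues $\xi^{k_i}$, $k_i\geq1$. The arcs $x(\sigma)=(a_i\sigma^{k_i})_i$ satisfy $x(\xi\sigma)=g^vx(\sigma)$, and a general one is not contained in $F_{\lambda_0}$. Along it the parameter $z$ of the pencil is invariant under $\sigma\mapsto\xi\sigma$. So it equals $\psi(\sigma^e)$, where $\psi$ is holomorphic and nonconstant, and $\psi(0)=0$.

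In the coordinates $(h,z\circ\lambda,\dots)$ put $\alpha(t)=(c_1t,\psi(t),c_3,c_4,\dots)$. As the small constants $c_i$ vary, these arcs sweep out an open set, so a general one is an arc in $U$. It has $\ord(u\circ\alpha)=v$, and \eqref{equiv} holds.
\end{proof}

Given finitely many cyclic pencils $(M_s,g_s)$ and pairs $(\lambda_s,u_s)$, we use the following notation.
\begin{itemize}
\item[-] $X^\circ\to U$ is the fibre product of the twists, over a common open set $U$.
\item[-] $Y^\circ\to U$ is the same fibre product with all $u_s$ replaced by $1$.
\item[-] $X$ and $Y$ are smooth projective compactifications of $X^\circ$ and $Y^\circ$.
\end{itemize}
An arc lifts to $X^\circ$ if and only if it lifts to each twist. The abelian group $C=\prod_s\langle g_s\rangle$ acts on $X^\circ$ and $Y^\circ$ over $U$, and $X^\circ/C\cong Y^\circ/C$. This is diagram \eqref{diagram}.

\section{Fourfolds with fundamental group $\Sn_n$}

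In this section we prove Theorem \ref{A}.

\subsection{The base}
Let $Z$ be the inverse image of a general plane $\PP^2\subset\PP^n$ under the quotient map $(\PP^1)^n\to(\PP^1)^n/\Sn_n=\PP^n$. By the theorems of Bertini and Lefschetz, $Z$ is a smooth simply connected surface. The $\Sn_n$-cover $Z\to\PP^2$ has ramification index $2$ over the discriminant curve $D$. By Remark \ref{arcs}, applied to $Z$,
\begin{equation}\label{pres}
\pi_1(\PP^2\setminus D)/\langle\langle\gamma_D^2\rangle\rangle\cong\Sn_n ,
\end{equation}
where $\gamma_D$ runs through the meridians of $D$.

The singular points of $D$ are nodes and cusps. At a node the cover is locally given by $z_1^2=a$, $z_2^2=b$. At a cusp it is locally the Galois closure of $z^3+az+b=0$.

Let $B\to\PP^2$ be obtained by blowing up each node once, each cusp three times, and two general points. We keep the name $D$ for the strict transform. Over a cusp the three exceptional curves are the monomial valuations with
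$$(\ord a,\ord b)=(1,1),\quad(1,2),\quad(2,3).$$
Their self-intersections are $-3,-2,-1$. By the Newton polygon of $z^3+az+b$, their meridians have order $3,2,1$ in $\Sn_n$.

Let $E_1,E_2,E_3$ be the sums over all cusps of the curves of these three types. Let $E_0$ be the sum of the curves over the nodes; their meridians have order $2$ in $\Sn_n$. The divisor $D+E_0+E_1+E_2+E_3$ has simple normal crossings, and among $D,E_0,E_1,E_2$ only $D$ and $E_0$ meet.

The projections from the two general points give a birational morphism
$$(\lambda_1,\lambda_2)\colon B\to\PP^1\times\PP^1 .$$

\subsection{The two pencils}
Let $M_1,M_2\to\PP^1$ be relatively minimal rational elliptic surfaces having a torsion section of order $6$, respectively $4$. Both occur in Beauville's list \cite{beauville}. Let $g_i$ be the translation by this section, and let $\Sigma_i\subset\PP^1$ be the set of critical values. The nontrivial powers of $g_i$ act freely on the smooth fibres. By the holomorphic Lefschetz formula each of them has a fixed point on $M_i$, necessarily over $\Sigma_i$.

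Put $T_i=\lambda_i^{-1}(\Sigma_i)$. After composing $\lambda_1$ and $\lambda_2$ with general automorphisms of $\PP^1$, we may assume that $T_i$ is a union of smooth fibres of $\lambda_i$ disjoint from $E_0,\dots,E_3$, that $D\cap T_i$ is finite, and that $D\cap T_1\cap T_2=\emptyset$.

We choose rational functions $f$, $f'$, $u_2$ on $B$ such that
\begin{align*}
\divi(f)&\equiv D+E_2+E_0+H_1 &&\pmod 2,\\
\divi(u_2)&\equiv 2D+2E_2+E_0+H_2 &&\pmod 4,\\
\divi(f')&\equiv E_1+H_3 &&\pmod 3 .
\end{align*}
Here $H_1$ and $H_2$ are general members of very ample linear systems in the required classes modulo $2$ and $4$.

The curve $H_3$ is chosen disjoint from $E_1$, as follows. Contract $E_1$; this gives a projective surface $\bar B$ with quotient singularities. The divisor $-E_1-3E_3$ has degree $0$ on each component of $E_1$, so its class comes from a line bundle on $\bar B$. Add to this bundle three times a sufficiently ample one, and let $H_3$ be the pull-back of a general member.

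Set $u_1=f^3f'^2$. We let $X$ be the fourfold associated with the pencils $M_i$ and the pairs $(\lambda_i,u_i)$, $i=1,2$. We take $U$ contained in $\PP^2\setminus D$ and disjoint from the exceptional curves.

\subsection{The fundamental group}

\begin{lemma}\label{onto}
The surjection $\pi_1(X^\circ)\to\pi_1(U)\to\Sn_n$ factors through $\pi_1(X)$.
\end{lemma}

\begin{proof}
Let $\alpha$ be an arc in $U$ which lifts to $X^\circ$, with centre $b\in B$. By Remark \ref{arcs} it suffices to show that $\alpha\cdot D$, $\alpha\cdot E_0$, $\alpha\cdot E_2$ are even and that $3$ divides $\alpha\cdot E_1$. By Lemma \ref{lift} b):
\begin{itemize}
\item[-] if $b\notin T_1\cup H_1$, then $\alpha\cdot(D+E_2+E_0)\equiv0\pmod2$;
\item[-] if $b\notin T_2\cup H_2$, then $\alpha\cdot(2D+2E_2+E_0)\equiv0\pmod4$;
\item[-] if $b\notin T_1\cup H_3$, then $\alpha\cdot E_1\equiv0\pmod3$.
\end{itemize}
The third congruence applies at every point of $E_1$. Since $H_1$ and $H_2$ are general, at least one of the first two applies at every point of $D\cup E_2\cup E_0$, and both apply at the points of $D\cap E_0$.

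If $b$ lies on only one of $D,E_2,E_0$, either congruence gives the claim. If $b\in D\cap E_0$, the second shows that $\alpha\cdot E_0$ is even, and then the first shows that $\alpha\cdot D$ is even.
\end{proof}

\begin{prop}
$\pi_1(X)\cong\Sn_n$.
\end{prop}

\begin{proof}
We show first that the fundamental group of a fibre of $X^\circ\to U$ maps trivially to $\pi_1(X)$. Let $\lambda_0\in\Sigma_1$. Take a small disc in a general fibre of $\lambda_2$, centred at the point where $\lambda_1=\lambda_0$. The $u_i$ have roots on this disc. So over the punctured disc $X^\circ$ is the product of the restriction of $M_1$ with a fixed elliptic curve, and arcs correspond to arcs.

It follows that the vanishing cycles of $M_1$ at $\lambda_0$ are trivial in $\pi_1(X)$, and so are their monodromy translates. These cycles generate the fundamental group of the fibre of $M_1$, because $M_1$ is simply connected and has a section. The same argument applies to $M_2$.

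Thus $\pi_1(X)$ is a quotient of $\pi_1(U)$ in which the loop of every liftable arc is trivial. We apply Lemma \ref{lift} a) to the zero sections. It shows that $\gamma_D^2$ is trivial, and that so are the meridians of all curves in $\PP^2\setminus U$ other than $D,H_1,H_2,H_3$.

The curves $H_1$ and $H_3$ meet each component of $T_1$ transversally in general points, and the same is true for $H_2$ and $T_2$. At such a point we apply Lemma \ref{kill} to one pencil and Lemma \ref{lift} a) to the other. This shows that the meridians of the $H_i$ are trivial too. By \eqref{pres}, $\pi_1(X)$ is a quotient of $\Sn_n$, and we conclude by Lemma \ref{onto}.
\end{proof}

\subsection{Zero-cycles}

\begin{prop}
$\CH_0(X)=\ZZ$.
\end{prop}

\begin{proof}
The variety $Y$ is birational to $M_1\times M_2$. So a smooth projective model $W$ of $X^\circ/C\cong Y^\circ/C$ is unirational, and $\CH_0(W)=\ZZ$. After blowing up we may assume that $X\to W$ is a morphism. Its general fibres are the $C$-orbits, which are therefore all rationally equivalent on $X$.

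The group $C$ acts by torsion translations on the two elliptic factors of each fibre of $X^\circ\to U$. Hence $cx-x$ is torsion in $\CH_0(X)$ for all $x\in X^\circ$ and $c\in C$. It follows that any two general points of $X$ have the same class in $\CH_0(X)\otimes\QQ$.

Every zero-cycle can be moved into a given dense open set, so all zero-cycles of degree $0$ are torsion. By Roitman's theorem \cite{roitman}, the torsion of $\CH_0(X)$ injects into the Albanese variety. The latter is trivial because $\pi_1(X)$ is finite.
\end{proof}

This completes the proof of Theorem \ref{A}.

\section{Intersections of diagonal hypersurfaces with a cyclic action}\label{pencils}

Fix a prime $\ell$ and an integer $a\geq1$, and put $q=\ell^{a-1}$. Let $d\geq\ell^2$ be a power of $\ell$. Let $\zeta$ and $\theta$ be primitive roots of unity of orders $d$ and $q$.

On $\PP^{2qd-1}$ we take coordinates $x_{c,i}$, with $0\leq c<q$ and $0\leq i<2d$. The numbers $z_{c,i}=\theta^c(i+1)$ are distinct and nonzero. We define
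$$
Q_k=\sum_{c,i}z_{c,i}^k\,x_{c,i}^d\quad(0\leq k<2q),\qquad
R=\sum_c x_{c,0}^{\,d-d/\ell}\,x_{c,\ell}^{\,d/\ell},
$$
$$
M=\{Q_1=\dots=Q_{2q-1}=0\},\qquad F_\lambda=M\cap\{Q_0+\lambda R=0\},
$$
and an automorphism $g$ by
$$
g^*x_{c,i}=x_{c+1,i}\quad(c<q-1),\qquad g^*x_{q-1,i}=\zeta^ix_{0,i}.
$$
We have $g^*Q_k=\theta^{-k}Q_k$ and $g^*R=R$. The power $g^q$ multiplies $x_{c,i}$ by $\zeta^i$, and $g$ has order $qd$.

By Vandermonde's determinant, a point of $F_0$ has more than $2q$ nonzero coordinates, and the Jacobian matrix of the $Q_k$ has maximal rank there. So $F_0$ is a smooth complete intersection. The same argument applies to $M$, which is a Fano variety. We have thus a cyclic pencil.

Its smooth members have odd dimension $r=2qd-2q-1\geq5$ and trivial canonical bundle. They are simply connected, and they have no holomorphic $p$-forms for $0<p<r$.

\subsection{The fixed points of the powers of $g$}

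\begin{prop}\label{fixed}
\hfill
\begin{itemize}
\item[i)] If $\ell^a\nmid v$, then $g^v$ has no fixed point on $F_\lambda$, for any $\lambda\in\CC$.
\item[ii)] $g^{\ell^a}$ fixes a base point of the pencil.
\item[iii)] $g$ fixes a point of $F_\infty$ which is not a base point.
\item[iv)] $g$ acts trivially on the holomorphic forms of each smooth $F_\lambda$, $\lambda\in\CC$.
\end{itemize}
\end{prop}

\begin{proof}
i) The group generated by $g^v$ contains $g^q$. An eigenspace of $g^q$ involves only the $2q$ coordinates $x_{c,i}$ with $i$ in one class modulo $d$. The form $R$ vanishes on it, since $\ell\not\equiv0\pmod d$. The $2q$ forms $Q_k$ have no common nontrivial zero on it, by Vandermonde.

ii) The eigenspaces of $g^{\ell q}$ give projective spaces of dimension $2\ell q-1\geq2q+1$. The base locus is defined by $2q+1$ equations, so it meets them.

iii) By the holomorphic Lefschetz formula, $g$ has a fixed point on the Fano variety $M$. By the proof of i), $R=0$ and $Q_0\neq0$ at this point.

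iv) By i), the holomorphic Lefschetz number of $g$ on $F_\lambda$ is $0$. As $r$ is odd, this says that $g$ acts as the identity on $H^r(F_\lambda,\sO)$.
\end{proof}

\subsection{The variation of the pencil}

Let $J$ be the set of the $2q$ indices $(c,i)$ with $i\in\{1,d+1\}$. We work in the chart $x_{0,2d-1}=1$, and let $y\in\CC^r$ be the vector of the affine coordinates whose index is not in $J$. Then $R$ depends only on $y$. By Vandermonde, the equations of $F_\lambda$ can be written as
\begin{equation}\label{solved}
x_\nu^d=P_\nu(y)+\lambda\, b_\nu R(y),\qquad\nu\in J,
\end{equation}
with polynomials $P_\nu$ and constants $b_\nu$ independent of $\lambda$. On a smooth $F_\lambda$ the canonical bundle is generated by the residue
$$
\omega_\lambda=\frac{dy_1\wedge\dots\wedge dy_r}{\prod_{\nu\in J}x_\nu^{d-1}} .
$$

\begin{lemma}\label{variation}
\hfill
\begin{itemize}
\item[i)] There is a constant $\epsilon>0$ such that
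$$\int_{F_\lambda}|\omega_\lambda|^2\geq\epsilon\,(1+|\lambda|)^{-4q/d}$$
for all $\lambda\in\CC$ with $F_\lambda$ smooth.
\item[ii)] The Kodaira--Spencer class of the pencil at $\lambda=0$ is nonzero.
\item[iii)] The automorphism $\tau$ which multiplies $x_{0,1}$ by $\zeta$ preserves each $F_\lambda$, and $\tau^*\omega_\lambda=\zeta\omega_\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Consider the subset of the unit polydisc in $\CC^r$ on which $|x_{c,0}|\leq(1+|\lambda|)^{-2/d}$ for all $c$. Its volume is $\pi^r(1+|\lambda|)^{-4q/d}$. Since $d-d/\ell\geq d/2$, we have $|\lambda R|\leq q$ on it. By \eqref{solved}, $F_\lambda$ covers this subset, and above it the $x_\nu$ are bounded independently of $\lambda$.

ii) The first order deformation is the section $(R,0,\dots,0)$ of the normal bundle $\sO_{F_0}(d)^{2q}$. By the Euler sequence, $H^0(F_0,T_{\PP^{2qd-1}}|_{F_0})$ consists of linear vector fields. If the class were zero, $R$ would therefore be a linear combination of the $Q_k$ and of the forms $x_\mu\,\partial Q_0/\partial x_\nu$. Every monomial in these is divisible by the $(d-1)$-st power of a variable. But all exponents in $R$ are at most $d-2$.

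iii) This is clear from the formulas.
\end{proof}

\section{Holomorphic forms on the fibre products}

We recall three standard facts about holomorphic forms.

\begin{rem}\label{forms}
1) Let $V\dashrightarrow W$ be a dominant map of smooth projective varieties. A rational form on $W$ is regular if and only if its pull-back to $V$ is regular.

2) Let $f\colon V\to U$ be smooth and projective, with $U$ smooth. Then $H^0(V,\Omega^p_V)$ has a natural filtration whose graded pieces inject into the spaces $H^0(U,\Omega_U^i\otimes f_*\Omega^{p-i}_{V/U})$. Hence a finite group which acts on $V$ over $U$, trivially on the holomorphic forms of the fibres, acts trivially on $H^0(V,\Omega_V^p)$.

3) Let $V\to W$ be a surjective morphism of smooth projective varieties with $\sO$-acyclic general fibre. The same filtration, together with 1), shows that every holomorphic form on $V$ is pulled back from $W$.
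\end{rem}

\begin{prop}\label{acyclic}
Take finitely many of the pencils of Section \ref{pencils}, with parameters $q_s,d_s$ such that $\sum_sq_s/d_s\leq1/2$, and constants $c_s\in\CC^*$. Let $V^\circ$ be the total space of the family $\prod_sF^{(s)}_{c_s\lambda}$ over the set of those $\lambda\in\CC$ for which all factors are smooth. Then a smooth compactification $V$ of $V^\circ$ is $\sO$-acyclic.
\end{prop}

\begin{proof}
For a set $I$ of indices, let $\omega_I$ be the wedge product of the relative forms $\omega^{(s)}_{c_s\lambda}$, $s\in I$. The $\omega_I$ are a basis of the holomorphic forms on each fibre. They belong to distinct characters of the group $\prod_s\langle\tau_s\rangle$.

Suppose that $\eta\neq0$ is a holomorphic $p$-form on $V$, $p>0$. We may assume that it is an eigenvector for this group. Its restriction to the fibres is then $\varphi(\lambda)\omega_I$, for a single $I\neq\emptyset$ and a rational function $\varphi$.

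Since $\eta$ is closed, this restriction is flat for the Gauss--Manin connection. The component of type $(p-1,1)$ of its derivative is
$$
\varphi\sum_{s\in I}\pm\,\omega_{I\setminus\{s\}}\wedge(\kappa_s\cdot\omega_{\{s\}}),
$$
where $\kappa_s$ is the Kodaira--Spencer class of the $s$-th factor. The summands lie in different K\"unneth components of $H^{p-1,1}$. They are nonzero near $\lambda=0$, by Lemma \ref{variation} ii) and the triviality of the canonical bundles. Hence $\varphi=0$.

So $\eta$ vanishes on the fibres. Therefore $\eta=\psi(\lambda)\,d\lambda\wedge\omega_I$, for a single, possibly empty, set $I$ and a nonzero rational function $\psi$. This is the pull-back of a form of top degree on the fibre product of the pencils indexed by $I$. By Remark \ref{forms} 1), that form is regular on a smooth compactification, and so it is square integrable. Since $\sum_s4q_s/d_s\leq2$, Fubini's theorem and Lemma \ref{variation} i) give
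$$
\int_\CC|\psi(\lambda)|^2(1+|\lambda|)^{-2}\,|d\lambda|^2<\infty .
$$
Local integrability forces $\psi$ to be a polynomial. But for a nonzero polynomial the integral diverges at infinity.
\end{proof}

\section{Orbifold fundamental groups}

We now come to the relative version of Theorem \ref{B}.

\begin{theo}\label{relative}
Let $E$ be a vector bundle of rank at least $2$ on a smooth projective variety $B_0$, and let $U_0\subset E$ be a Zariski open neighbourhood of the zero section. Let $G$ be a finite group acting on a smooth projective variety $Z$. Suppose that $G$ acts freely on a dense invariant open set $Z_0\subset Z$, and that $Z_0/G\cong U_0$.

Then there is a smooth projective variety $X$ with
$$
\pi_1(X)\cong\pi_1^{orb}(Z,G),\qquad H^0(X,\Omega_X^p)\cong H^0(B_0,\Omega^p_{B_0})\ \text{ for all }p.
$$
The corresponding \'etale $G$-cover of $X$ has a dominant rational map to $Z$.
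\end{theo}

\begin{proof}
{\em Step 1: the base.} Let $P$ be the projective completion of $E$. Choose a smooth projective compactification $B$ of $U_0$ which has morphisms to $P$ and to $Z/G$, and whose boundary $\Delta=\bigcup\Delta_j$ has simple normal crossings. Let $\gamma_j$ be a meridian of $\Delta_j$, and let $m_j$ be the order of its image in $G$. We claim that
\begin{equation}\label{orb}
\pi_1^{orb}(Z,G)=\pi_1(U_0)/\langle\langle\gamma_j^{m_j}\rangle\rangle .
\end{equation}
Indeed, the left hand side is the quotient of $\pi_1(U_0)$ by the kernel of $\pi_1(Z_0)\to\pi_1(Z)$. This kernel contains $\gamma_j^{m_j}$, which is the loop of an arc in $Z_0$. It is normally generated by the meridians of the divisors in $Z\setminus Z_0$. Each of these is conjugate to some $\gamma_j^{m_j}$, because $B\to Z/G$ is an isomorphism over the general point of every divisor of $Z/G$.

\smallskip
{\em Step 2: the functions $\lambda$.} Trivialize $E$ over finitely many open sets covering $B_0$. Let $\Lambda$ be the finite set of the functions $\lambda=1/t$, where $t$ runs through the resulting linear coordinates on the fibres. They have the following properties.
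\begin{itemize}
\item[-] At every point of $P$ outside the zero section, hence at every point of $\Delta$, some $\lambda\in\Lambda$ is regular.
\item[-] Each $\lambda=1/t$ has a simple pole along a prime divisor $T_\lambda\not\subset\Delta$, namely the closure of $\{t=0\}$.
\item[-] On a general line through the origin in a general fibre of $E$, the $\lambda\in\Lambda$ are nonzero constant multiples of one coordinate.
\end{itemize}

\smallskip
{\em Step 3: the twist.} Our indices are the quadruples $s=(j,\ell,\lambda,k)$, where $\ell$ is a prime dividing $m_j$, $\lambda\in\Lambda$, and $1\leq k\leq\dim B$. For such an $s$ put $\lambda_s=\lambda$, and let $\ell^a$ be the exact power of $\ell$ in $m_j$. We attach to $s$ the pencil of Section \ref{pencils} for these $\ell$ and $a$. The degrees $d_s$ are taken so large that $\sum_sq_s/d_s\leq1/2$.

Let $A$ be a general very ample divisor on $B$ such that all the classes $\ell^aA-\Delta_j$ are very ample. Choose independently general members $H_s\in|\ell^aA-\Delta_j|$, and functions $u_s$ with
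$$
\divi(u_s)=\Delta_j+H_s-\ell^aA .
$$
For fixed $j,\ell,\lambda$, the $\dim B$ divisors $H_s$ have no common point on $\Delta_j$. Let $X$ and $Y$ be the varieties associated with these data, with $U\subset U_0$.

\smallskip
{\em Step 4: the fundamental group.} The fibres of $X^\circ\to U$ are simply connected, so $\pi_1(X^\circ)=\pi_1(U)$. By Remark \ref{arcs}, $\pi_1(X)=\pi_1(U)/K$, where $K$ is normally generated by the loops of the arcs which lift to $X^\circ$. Let $K'$ be the kernel of the surjection of $\pi_1(U)$ onto the group \eqref{orb}. We show that $K=K'$.

Let $\alpha$ be a liftable arc with centre $b$. Suppose that $b\in\Delta_j$, and let $\ell$ be a prime dividing $m_j$. There is an index $s=(j,\ell,\lambda,k)$ such that $\lambda$ is regular at $b$ and $b\notin H_s$. By Lemma \ref{lift} b) and Proposition \ref{fixed} i),
$$
\alpha\cdot\Delta_j\equiv\ord(u_s\circ\alpha)\equiv0\pmod{\ell^a}.
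$$
Hence $m_j$ divides $\alpha\cdot\Delta_j$ for every $j$, and the loop of $\alpha$ lies in $K'$. Thus $K\subset K'$.

Conversely, by Lemma \ref{lift} a) and Proposition \ref{fixed} ii), an arc $\alpha$ lifts to the $s$-th twist as soon as $\ell^a$ divides $\ord(u_s\circ\alpha)$. So $K$ contains the $\gamma_j^{m_j}$, as well as the meridians of all components of $B\setminus U$ other than the $\Delta_j$ and the $H_s$.

It remains to treat $H_s$. It meets $T_{\lambda_s}$ transversally at a general point of $T_{\lambda_s}$, which lies outside $\Delta$, $A$ and the other $H_{s'}$. By Proposition \ref{fixed} iii), Lemma \ref{kill} applies at this point with $v=1$ and $\lambda_0=\infty$. The resulting arc also lifts to the other twists, since the $u_{s'}$ are units there. Up to meridians already known to lie in $K$, its loop is a meridian of $H_s$. Hence $K'\subset K$.

Over $X^\circ$ the corresponding $G$-cover is $X^\circ\times_{U_0}Z_0$, and this dominates $Z$.

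\smallskip
{\em Step 5: the holomorphic forms.} Compose $Y^\circ\to U$ with the projection from the zero section onto the bundle $\PP(E)$ of lines in $E$. By Step 2, the general fibre is birational to a variety $V$ as in Proposition \ref{acyclic}. By Remark \ref{forms} 3), all holomorphic forms on $Y$ come from $\PP(E)$, hence from $B_0$.

Now let $\eta$ be a holomorphic form on $X$. By Proposition \ref{fixed} iv) and Remark \ref{forms} 2), it is $C$-invariant. So it descends to a smooth model of $X^\circ/C\cong Y^\circ/C$, where it is regular by Remark \ref{forms} 1). Its pull-back to $Y$ comes from $B_0$, and therefore so does $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Replacing $Z$ by $Z\times\PP^2$, we may assume that $n=\dim Z\geq2$. Since $Z/G$ is rational, there is a dense open set $Z_0$ on which $G$ acts freely and whose quotient is a neighbourhood of the origin in $\CC^n$. Apply Theorem \ref{relative} with $B_0$ a point.
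\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
i) After multiplying by a projective space the quotient becomes rational, and Theorem \ref{B} applies. If $V$ is a faithful representation with $V/G$ rational, take $Z=\PP(V\oplus\CC)$. For $G\subset PGL_3(\CC)$ take $Z=\PP^2$; the quotient is rational by Castelnuovo's theorem.

ii) Let $\Gamma=\pi_1(B_0)$ with $B_0$ $\sO$-acyclic. Let $\bar\Gamma$ be the image of $\Gamma$ in $\Aut(N)$, and let $B_1\to B_0$ be the corresponding \'etale cover. Write $N=\ZZ^\Omega/L$, where $\Omega$ is a finite $\bar\Gamma$-set with at least two elements. The torus $T=L\otimes\CC^*$ has an equivariant isogeny onto $(\CC^*)^\Omega$ with kernel $N$.

The group $G=N\rtimes\bar\Gamma$ acts freely on $Z_0=B_1\times T$. The quotient is an open subset of the vector bundle $E=(B_1\times\CC^\Omega)/\bar\Gamma$. It contains the section $(1,\dots,1)$, which we translate to the zero section.

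Let $\bar T$ be a smooth projective $G$-equivariant compactification of $T$, and put $Z=B_1\times\bar T$. Being rational, $\bar T$ is simply connected. Hence
$$\pi_1^{orb}(Z,G)=\Gamma\times_{\bar\Gamma}G=N\rtimes\Gamma,$$
and Theorem \ref{relative} applies.

iii) Map the given variety finitely onto $\PP^n$, and apply Theorem \ref{B} to an equivariant smooth model $Z$ of the Galois closure.
\end{proof}

\begin{rem}
By Corollary \ref{C} i), every finite group would be the fundamental group of an $\sO$-acyclic variety if every finite group acted faithfully on some simply connected smooth projective variety with rational quotient. We do not know whether this is true.
\end{rem}

\end{document}
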